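\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Symmetry and classification of steady capillary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all two-dimensional steady irrotational capillary waves, on deep water and over a flat bed. Apart from uniform flows, they are the explicit waves found by Crapper in 1957 and by Kinnersley in 1976. The only hypothesis is that the speed of the fluid is bounded above and away from zero. Periodicity and symmetry are conclusions, the amplitude is arbitrary, and the surface may overhang. The same method shows that the only steady bubbles in a circulating flow are discs and the bubbles of Wegmann and Crowdy, and that the only deep-water waves with constant vorticity, in the absence of gravity and surface tension, are those of Hur and Wheeler. In all these problems, therefore, steady solutions are symmetric. This is no longer true when there are two free surfaces: we construct periodic capillary waves on a fluid sheet that have no axis of symmetry.
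\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with two-dimensional steady irrotational flows whose free surface is governed by surface tension alone. We take the complex potential $\zeta=\varphi+i\psi$ as the independent variable. It ranges over a domain $\D$, which is the half-plane $\psi<0$ for infinite depth and the strip $0<\psi<h$ for finite depth. The upper boundary of $\D$ is called the \emph{surface}, and the lower boundary of the strip the \emph{bed}. The position in the physical plane is a holomorphic function $Z(\zeta)$, and we write
\[
Z'=e^{-\omega},\qquad \omega=\tau+i\theta .
\]
Then $e^\tau$ is the speed of the fluid, $-\theta$ is the direction of the flow, and the surface has curvature $\mathcal K=-e^\tau\theta_\varphi=e^\tau\tau_\psi$. Bernoulli's law states that $\frac12e^{2\tau}-T\mathcal K$ is constant on the surface, where $T>0$ is the coefficient of surface tension. Equivalently,
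\begin{equation}\label{E-AB}
\tau_\psi=Ae^{\tau}-Be^{-\tau}\qquad\text{on the surface},
\end{equation}
with $A=1/(2T)$ and $B\in\R$.

By a \emph{steady capillary wave} we mean a function $\omega\in C^1(\overline\D)$ that is holomorphic in $\D$, is real on the bed if there is one, satisfies \eqref{E-AB}, and has bounded real part. The wave is \emph{flat} if $\omega$ is constant. All smooth periodic and solitary waves are included (see Remark~\ref{R-physical}). We assume no periodicity, decay or symmetry, and $Z$ need not be injective. By Lemma~\ref{L-normal}, a wave that is not flat has $B>0$. A choice of the units of length and speed then turns \eqref{E-AB} into
\begin{equation}\label{E-sinh}
\tau_\psi=\sinh\tau\qquad\text{on the surface}.
\end{equation}

Our starting point is the relation between symmetry and steadiness. Ehrnstr\"om, Holden and Raynaud \cite{EHR}, and Bruell, Ehrnstr\"om, Geyer and Pei \cite{BEGP}, showed for a wide class of evolution equations that a solution which is symmetric at all times is a travelling wave. In \cite{BEGP} this is called principle (P1), and one of the examples there is the free-boundary Euler system without gravity. The converse is more delicate. For gravity waves it has been proved for solitary waves \cite{CS} and for periodic waves that are monotone between crests and troughs \cite{Gar,CEW}. On the other hand, asymmetric waves were computed in \cite{Zuf}, and have been constructed for flows with vorticity \cite{KL,WYZ}.

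For capillary waves we prove the converse with no condition on the shape of the wave, and we do so by finding all solutions.

\begin{theorem}[Infinite depth]\label{T-deep}
Consider a steady capillary wave of infinite depth that is not flat, normalised by \eqref{E-sinh}. Up to a translation of $\varphi$ and a rigid motion of the physical plane,
\begin{equation}\label{E-Crapper}
Z(\zeta)=\zeta+\frac{4i}{\nu\,(1+ae^{-i\nu\zeta})},\qquad 0<a<1,\quad \nu=\frac{1+a^2}{1-a^2}.
\end{equation}
\end{theorem}

In the next statement $k'=\sqrt{1-k^2}$, and $K$, $K'$ are the complete elliptic integrals of the first kind with moduli $k$, $k'$.

\begin{theorem}[Finite depth]\label{T-finite}
Consider a steady capillary wave of finite depth that is not flat, normalised by \eqref{E-sinh}. Up to a translation of $\varphi$,
\begin{equation}\label{E-Kinnersley}
Z'(\zeta)=\left(\frac{1-\sqrt k\,\sn(\nu\zeta,k)}{1+\sqrt k\,\sn(\nu\zeta,k)}\right)^2,
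\end{equation}
where $0<k<1$, $0<\nu h<K'/2$, and
\begin{equation}\label{E-dispersion}
\nu k'^2\,\frac{\sn\cn}{\dn}\cdot\frac{\dn^2-k}{\dn^2+k}=1,
\end{equation}
the elliptic functions in \eqref{E-dispersion} having argument $\nu h$ and modulus $k'$.
\end{theorem}

These are the waves of Crapper \cite{Cra} and of Kinnersley \cite{Kin}. In particular, \emph{every steady capillary wave is periodic and symmetric}. There are no secondary bifurcations, of any period, and no isolated branches.

The question whether Crapper's waves are the only ones was studied by Okamoto and Sh\=oji \cite{OS}, who excluded secondary bifurcation from them. Okamoto \cite{Oka} then proved uniqueness among symmetric periodic waves that satisfy a sign condition on half a period. His argument is related to the work of Amick and Toland \cite{AT} and Toland \cite{Tol} on the Benjamin--Ono and Peierls--Nabarro equations. Solitary capillary waves were ruled out by Ifrim and Tataru \cite{IT} in infinite depth, and by Ifrim, Pineau, Tataru and Taylor \cite{IPTT} in finite depth. For classical solutions, all these results are contained in Theorems~\ref{T-deep} and~\ref{T-finite}. To our knowledge, both theorems are new even for waves that are assumed to be periodic and symmetric.

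Two further problems can be solved in the same way. A \emph{steady bubble} is a smooth Jordan curve, together with an irrotational flow in its exterior that is tangent to the curve, tends to zero at infinity, and satisfies Bernoulli's law with $T>0$.

\begin{theorem}[Bubbles]\label{T-bubble}
Up to a similarity, a steady bubble is a circle or the image of $|\xi|=1$ under
\begin{equation}\label{E-WC}
\xi\mapsto\xi-\frac{4m}{(m-1)^2}\,\frac{a\,\xi}{\xi^m-a},
\end{equation}
for an integer $m\ge2$ and some $0<a<\frac{m-1}{m+1}$.
\end{theorem}

The bubbles \eqref{E-WC} were found by Wegmann and Crowdy \cite{WC}. Rigidity of the circle for small Weber numbers was proved by Niebel \cite{Nie}.

The second problem is the Euler system considered in \cite{BEGP}, which has neither gravity nor surface tension. We take it in infinite depth and with constant vorticity. Hur and Wheeler \cite{HW} showed that Crapper's profiles solve this problem too.

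\begin{theorem}[Constant vorticity]\label{T-vorticity}
Let $Z$ be a conformal map of the lower half-plane onto a domain $\Omega$, smooth up to the boundary, with $|Z'|$ bounded above and away from zero. Suppose that $\Omega$ carries a steady Euler flow, smooth up to the boundary, with bounded velocity gradient and constant vorticity $\gamma\ne0$. Suppose also that the flow is tangent to $\partial\Omega$ and that the pressure is constant there. Then $\partial\Omega$ is a line or is similar to a Crapper profile. In the latter case the flow is determined by $\Omega$ and $\gamma$.
\end{theorem}

The hypothesis on $Z$ holds for every smooth periodic surface. Our last result shows that the symmetry in Theorem~\ref{T-finite} is lost when the bed is replaced by a second free surface.

\begin{theorem}[Two free surfaces]\label{T-sheet}
On a sheet of fluid with the same surface tension and the same exterior pressure on both sides, there are smooth periodic steady irrotational waves, of arbitrarily small amplitude, for which neither surface has a vertical axis of symmetry.
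\end{theorem}

Waves on sheets other than those of \cite{Kin} were computed in \cite{BV}.

The proofs of the classification theorems rest on a linear system of ordinary differential equations in $\zeta$, which depends on a spectral parameter $p$. Condition \eqref{E-sinh} makes a certain Hermitian form on its solutions constant along the surface. Integrable structure of this kind has been used before. Tanveer \cite{Tan} and Crowdy \cite{Cro} continued capillary flows analytically by means of a Riccati equation. The matrix that we study in Section~\ref{S-finite} is a version of Sklyanin's monodromy matrix for integrable boundary conditions \cite{Skl}. Cerezo, Fern\'andez and Mira \cite{CFM} showed that ring domains for Serrin's overdetermined problem are algebro-geometric potentials of the mKdV hierarchy.

Such structure does not by itself limit the complexity of a solution. The limit comes here from a positivity property of the null vectors of the Hermitian form, stated in \eqref{E-positive}. Since the flow has no singularities in the fluid, this property determines a winding number in the variable $p$. The winding number leaves room for only one free pole, or one free pair of zeros, and this forces $\omega$ to solve an explicit ordinary differential equation.

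The linear system is introduced in Section~\ref{S-form}. Section~\ref{S-deep} treats infinite depth and bubbles, Section~\ref{S-finite} finite depth, and Section~\ref{S-sheet} fluid sheets. In Section~\ref{S-Euler} we prove Theorem~\ref{T-vorticity} and return to principle (P1).

\section{A conserved Hermitian form}\label{S-form}

We first justify the normalisation \eqref{E-sinh}.

\begin{lemma}\label{L-normal}
Let $\tau\in C^1(\overline\D)$ be bounded and harmonic, with $\tau_\psi=0$ on the bed if there is one. Suppose that \eqref{E-AB} holds for some $A,B\in\R$. Then $\tau$ is smooth on $\overline\D$, with bounded derivatives of all orders. If $\tau$ is not constant, then $A>0$ and $B>0$.
\end{lemma}

\begin{proof}
In finite depth, extend $\tau$ evenly across the bed. The Neumann data are bounded, so local estimates give a uniform H\"older bound for $\tau$. Repeated use of Schauder estimates then bounds all derivatives.

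The infimum $\tau_-$ and the supremum $\tau_+$ of $\tau$ are the same as those over the surface. A suitable limit of horizontal translates of $\tau$ therefore attains its minimum $\tau_-$ at a surface point, where its $\psi$-derivative is nonpositive. Arguing likewise for $\tau_+$, we find
\[
Ae^{2\tau_-}\le B\le Ae^{2\tau_+}.
\]
If $\tau_-<\tau_+$, then either $A,B>0$ or $A=B=0$. In the second case $\tau$ extends by reflection to a bounded harmonic function on the plane, which is constant.
\end{proof}

When $A,B>0$, the right-hand side of \eqref{E-AB} equals $2\sqrt{AB}\sinh(\tau-\tau_0)$ for some $\tau_0\in\R$. Subtracting $\tau_0$ from $\omega$ and dilating $\zeta$ gives \eqref{E-sinh}.

\begin{remark}\label{R-physical}
Let a simply connected fluid domain be bounded by a smooth curve, or by a smooth curve and a flat bed. Suppose that the stream function is negative and vanishes on the surface, or, respectively, is bounded and takes two different constant values on the two boundaries. Its composition with a Riemann map from a half-plane or a strip is then an affine function. Hence the complex potential maps the fluid conformally onto $\D$, whether or not the surface is a graph. The function $\tau$ is bounded if the wave is periodic, or if the velocity tends to a nonzero constant at infinity.
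\end{remark}

Let $\omega$ satisfy \eqref{E-sinh}. Fix $\sigma\ge0$, which will be zero except in the case of bubbles. For $p\in\C$, consider the system
\begin{equation}\label{E-system}
f_1'=\tfrac12(p+i\sigma)e^{-\omega}f_2,\qquad f_2'=\tfrac12(p-i\sigma)e^{\omega}f_1
\end{equation}
on $\overline\D$, where the prime denotes $d/d\zeta$. Its solutions form a two-dimensional space, and the Wronskian $[g,f]=g_1f_2-g_2f_1$ of two solutions is constant. In the variables $w_\pm=e^{\omega/2}f_1\pm e^{-\omega/2}f_2$ the system reads
\begin{equation}\label{E-w}
w_\pm'=\pm\tfrac12p\,w_\pm+\tfrac12(\omega'\mp i\sigma)\,w_\mp .
\end{equation}
For real $p$ and two solutions $g,f$, define on the surface
\begin{equation}\label{E-Q}
Q(g,f)=g_1\bar f_1-g_2\bar f_2+i(p-i\sigma)e^{i\theta}g_1\bar f_2-i(p+i\sigma)e^{-i\theta}g_2\bar f_1 .
\end{equation}
We call $f$ \emph{null} if $Q(f,f)=0$.

\begin{lemma}\label{L-form}
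Let $p$ be real. Then $Q(g,f)$ is constant along the surface. If $f\neq0$ is null, there is a constant $\mu\in\C$ such that $Q(g,f)=\mu[g,f]$ for all solutions $g$. On the surface one then has
\begin{equation}\label{E-reflection}
\mu f_1=\bar f_2+i(p+i\sigma)e^{-i\theta}\bar f_1,\qquad
\mu f_2=\bar f_1+i(p-i\sigma)e^{i\theta}\bar f_2,
\end{equation}
and, with $X=(p-i\sigma)e^{i\theta}f_1\bar f_2$,
\begin{equation}\label{E-positive}
\mu f_1f_2=\tfrac12\big(|f_1|^2+|f_2|^2\big)+i\Re X .
\end{equation}
In particular, $\Re(\mu f_1f_2)>0$ on the surface.
\end{lemma}

\begin{proof}
For any solution $f$ we have $Q(f,f)=|f_1|^2-|f_2|^2-2\Im X$. By \eqref{E-system},
\[
\partial_\varphi|f_1|^2=e^{-\tau}\Re X,\qquad \partial_\varphi|f_2|^2=e^{\tau}\Re X,
\]
and
\[
\partial_\varphi X=i\theta_\varphi X+\tfrac12(p^2+\sigma^2)\big(e^{-\tau}|f_2|^2+e^\tau|f_1|^2\big).
\]
Hence $\partial_\varphi Q(f,f)=-2(\sinh\tau+\theta_\varphi)\Re X$. This vanishes on the surface, since $\theta_\varphi=-\tau_\psi$. The first assertion follows by polarisation.

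If $f\ne0$ is null, the linear functional $Q(\cdot,f)$ vanishes at $f$, and so is a multiple of $[\cdot,f]$. The value of $g$ at a given surface point is arbitrary, so comparing the coefficients of $g_1$ and $g_2$ gives \eqref{E-reflection}. Multiplying these two identities by $f_2$ and $f_1$, respectively, and adding, we obtain \eqref{E-positive}.
\end{proof}

\section{Infinite depth}\label{S-deep}

Theorems~\ref{T-deep} and~\ref{T-bubble} both follow from the next result.

\begin{proposition}\label{P-deep}
Let $\omega$ be holomorphic in $\psi<0$ and smooth up to the boundary, and let it satisfy \eqref{E-sinh}. Let $\sigma\ge0$. Suppose that $\chi=\omega+i\sigma\zeta$ is not constant, has bounded real part, and is periodic in $\varphi$ if $\sigma>0$. Suppose also that $|\chi'|\le\rho(\psi)$ for an increasing function $\rho$ on $(-\infty,0]$ with
\[
\int_{-\infty}^0(1+\sigma|\psi|)\rho(\psi)\,d\psi<\infty .
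\]
Then there are $\nu>0$ and $c,E_0\in\C\setminus\{0\}$ such that
\begin{equation}\label{E-Moebius}
e^{\chi/2}=E_0\,\frac{1+(1-\sigma/\nu)\,ce^{-i\nu\zeta}}{1-(1+\sigma/\nu)\,ce^{-i\nu\zeta}} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a solution normalised at infinite depth.} For $\Im p\le0$ we seek a solution of \eqref{E-w} of the form $w_\pm=e^{p\zeta/2}n_\pm$, where
\[
n_+(\zeta)=2+\frac12\int_{\zeta-i\infty}^{\zeta}(\omega'-i\sigma)\,n_-\,d\zeta_1,\qquad
n_-(\zeta)=\frac12\int_{\zeta-i\infty}^{\zeta}e^{p(\zeta_1-\zeta)}\chi'\,n_+\,d\zeta_1 .
\]
The integrals are taken along vertical lines, so the exponential has modulus at most one. Inserting the second equation into the first gives a Volterra equation for $n_+$. Its kernel is bounded by the integrable function $C(1+\sigma|\psi_1|)\rho(\psi_1)$ of the integration variable, uniformly in $p$ and $\zeta$.

Iteration therefore produces functions $n_\pm$ that are bounded and continuous for $\Im p\le0$, $\psi\le0$, and holomorphic in each variable in the interior. They satisfy $(n_+,n_-)\to(2,0)$ as $\psi\to-\infty$. By the Riemann--Lebesgue lemma, the kernel tends to zero pointwise as $|p|\to\infty$. Dominated convergence gives $n_+\to2$ for fixed $\zeta$, and the second equation then gives $n_-\to0$.

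Write the corresponding solution of \eqref{E-system} as $f=e^{p\zeta/2}F$. Then $F$ is bounded on the surface. The product $F_1F_2=\frac14(n_+^2-n_-^2)$ is bounded on $\overline\D$ and tends to $1$ as $\psi\to-\infty$. Moreover,
\begin{equation}\label{E-Finfty}
F\to(e^{-\omega/2},e^{\omega/2})\qquad\text{as }|p|\to\infty,\ \Im p\le0 .
\end{equation}

\emph{Step 2: absence of zeros.} For real $p\ne0$, the solution $f$ tends to zero at one end of the surface, and is therefore null. By continuity it is null for $p=0$ too. Let $\mu(p)$ be the constant of Lemma~\ref{L-form}. As $e^{p\zeta/2}$ is positive on the surface, \eqref{E-reflection} holds for $F$, and $\Re(\mu F_1F_2)>0$ there. This function is bounded and harmonic in $\zeta$, so it is nonnegative in $\D$. Letting $\psi\to-\infty$, we obtain
\begin{equation}\label{E-remu}
\Re\mu(p)\ge0,\qquad p\in\R .
\end{equation}
It follows that $F_1F_2\notin(-\infty,0]$ on the surface, for all real $p$.

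Now fix a surface point and regard $F$ as a function of $p$. The product $F_1F_2$ tends to $1$ at infinity and avoids $(-\infty,0]$ on the real line. By the argument principle, $F_1$ and $F_2$ have no zeros in $\Im p\le0$.

\emph{Step 3: the quotient $F_2/F_1$ is a M\"obius function of $p$.} For $\Im p\ge0$, put $F_j^*(p)=\overline{F_j(\bar p)}$ and
\[
N_1=F_2^*+i(p+i\sigma)e^{-i\theta}F_1^*,\qquad N_2=F_1^*+i(p-i\sigma)e^{i\theta}F_2^* .
\]
These functions are holomorphic in $\Im p>0$, and $N_j=\mu F_j$ on $\R$ by \eqref{E-reflection}. By \eqref{E-Finfty},
\[
(N_1,N_2)/(ip)\to(e^{-\omega/2},e^{\omega/2})\qquad\text{as }|p|\to\infty .
\]
Thus $\mu$ is continuous and nonzero on $\R$, and $\mu/(ip)\to1$. In view of \eqref{E-remu}, the argument of $\mu$ increases by exactly $\pi$ along the real line. The argument of $F_1$ has no net change, by Step~2. Along a large upper semicircle, the argument of $N_1$ increases by $\pi+o(1)$. Hence $N_1$ has exactly one zero in $\Im p>0$.

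Define $G=F_2/F_1$ for $\Im p\le0$ and $G=N_2/N_1$ for $\Im p\ge0$. The two definitions agree on $\R$. So $G$ is meromorphic in $\C$, has at most one pole, which is simple, and tends to $e^\omega$ at infinity. Consequently
\[
G=e^{\omega}\,\frac{p+\alpha}{p+\beta},
\]
where $\alpha,\beta\in\C$ depend on the surface point.

\emph{Step 4: a differential equation for $\chi$.} By \eqref{E-system},
\begin{equation}\label{E-Riccati}
2G'/G=(p-i\sigma)e^{\omega}/G-(p+i\sigma)e^{-\omega}G .
\end{equation}
If $G$ were independent of $p$ at every surface point, this would give $\chi'=0$. Hence $\alpha\neq\beta$ on some open interval of the surface. There $\alpha$ and $\beta$ are smooth, since a M\"obius function is determined by three of its values. Equation \eqref{E-Riccati} becomes
\[
\omega'+\frac{\alpha'}{p+\alpha}-\frac{\beta'}{p+\beta}
=\frac{(p-i\sigma)(p+\beta)}{2(p+\alpha)}-\frac{(p+i\sigma)(p+\alpha)}{2(p+\beta)} .
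\]
Comparing the limits at infinity and the two residues, we find
\[
\chi'=\beta-\alpha,\qquad \alpha'=-\tfrac12(\alpha+i\sigma)\chi',\qquad \beta'=\tfrac12(\beta-i\sigma)\chi' .
\]
With $E=e^{\chi/2}$, the functions $(\alpha+i\sigma)E$ and $(\beta-i\sigma)/E$ are therefore constant. Since $E'=\frac12(\beta-\alpha)E$, it follows that
\begin{equation}\label{E-E}
E'=C_1+i\sigma E+C_2E^2
\end{equation}
for some $C_1,C_2\in\C$. This holds on an interval of the boundary, and hence throughout $\D$.

\emph{Step 5: integration.} By the bound on $\chi'$, the function $E$ converges uniformly to a constant $E_0\ne0$ as $\psi\to-\infty$, and $E_0$ is an equilibrium of \eqref{E-E}. As $E$ is not constant, it never equals $E_0$. The function $Y=E_0/(E-E_0)$ satisfies
\[
Y'=-bY-\tfrac12(b-i\sigma),\qquad b=2C_2E_0+i\sigma,
\]
and $|Y|\to\infty$ uniformly as $\psi\to-\infty$. If $b=0$, then $Y'=i\sigma/2$. For $\sigma=0$ this makes $Y$ constant, and for $\sigma>0$ it contradicts periodicity. So $b\ne0$, and
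\[
Y=\frac{e^{-b\zeta}}{2c}-\frac{b-i\sigma}{2b}
\]
for some $c\ne0$. Uniform divergence as $\psi\to-\infty$ forces $b=-i\nu$ with $\nu>0$. This gives \eqref{E-Moebius}.
\end{proof}

\subsection{Waves}
The decay required in Proposition~\ref{P-deep} is not part of our hypotheses. It follows from the balance of momentum at the surface.

\begin{proof}[Proof of Theorem~\ref{T-deep}]
The function
\[
H=e^{-\omega}-\overline{e^{\omega}}=-2e^{-i\theta}\sinh\tau
\]
is bounded and harmonic, and so is the Poisson integral of its boundary values. By \eqref{E-sinh}, these equal $2i\,\partial_\varphi e^{-i\theta}$. Moving the derivative onto the Poisson kernel, we obtain
\[
|\sinh\tau|\le\frac{2}{\pi|\psi|} .
\]
Interior gradient estimates and Lemma~\ref{L-normal} now give $|\omega'|\le C/(1+\psi^2)$. Proposition~\ref{P-deep}, with $\sigma=0$, shows that
\[
e^{\omega/2}=E_0\,\frac{1+ce^{-i\nu\zeta}}{1-ce^{-i\nu\zeta}} .
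\]
Here $|E_0|=1$, since $\tau\to0$ at infinite depth, and $|c|<1$, since $e^{\omega/2}$ has no zeros or poles in $\overline\D$. After a rotation and a translation of $\varphi$, we have $E_0=1$ and $c=a\in(0,1)$. At $\zeta=0$, condition \eqref{E-sinh} reads
\[
\frac{4\nu a}{1-a^2}=\frac{4a(1+a^2)}{(1-a^2)^2},
\]
which determines $\nu$. Integration of $Z'=e^{-\omega}$ yields \eqref{E-Crapper}.
\end{proof}

\subsection{Bubbles}

\begin{proof}[Proof of Theorem~\ref{T-bubble}]
If the circulation vanishes, the fluid is at rest and the curvature is constant. Otherwise we reverse the flow if necessary, and choose units so that the circulation is $2\pi$. The complex potential is then given by $\xi=e^{i\zeta}$, where $\xi$ maps the fluid conformally onto $|\xi|>1$. Hence $\omega$ is defined for $\psi\le0$ and satisfies \eqref{E-AB}, and $\omega+i\zeta$ is a holomorphic function of $1/\xi$ in the unit disc.

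We claim that $B>0$ unless the bubble is a disc. Let $L=\int e^{-\tau}d\varphi$ be its perimeter and $S$ its area, all integrals being taken over one period of the surface. Integration of \eqref{E-AB} gives
\[
2\pi=A\int e^\tau d\varphi-BL .
\]
Equation \eqref{E-AB} may also be written $\partial_\varphi e^{-i\theta}=i\big(A\overline{e^\omega}-BZ'\big)$. Multiply this by $\bar Z$ and integrate. Since $\int Ze^{\omega}d\varphi=-2\pi i$ by Cauchy's theorem, and $\int\bar ZZ'\,d\varphi=2iS$, the result is $L=2\pi A-2BS$. By the Cauchy--Schwarz inequality,
\[
2\pi L=AL\int e^\tau d\varphi-BL^2\ge4\pi^2A-BL^2=2\pi L-B(L^2-4\pi S).
\]
If $B\le0$, the isoperimetric inequality forces equality. Then $\tau$ is constant on the surface, hence so is the curvature. This proves the claim.

For a non-circular bubble we may thus rescale to \eqref{E-sinh}. Then $\xi=e^{i\sigma\zeta}$ for some $\sigma>0$. The function $\chi=\omega+i\sigma\zeta$ is non-constant and $2\pi/\sigma$-periodic, and $\chi'$ decays exponentially with depth. Proposition~\ref{P-deep} applies, and periodicity gives $\nu=m\sigma$ for a positive integer $m$. So $dZ/d\xi$ is a constant multiple of
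\[
\left(\frac{1-(1+1/m)\,c\,\xi^{-m}}{1+(1-1/m)\,c\,\xi^{-m}}\right)^2 .
\]
For $m=1$ this function has no single-valued primitive. For $m\ge2$ it is the derivative of \eqref{E-WC}, with $a=-(1-1/m)c$. It has no zeros in $|\xi|\ge1$, so $|a|<\frac{m-1}{m+1}$. A rotation makes $a$ positive.
\end{proof}

\section{Finite depth}\label{S-finite}

In this section $\sigma=0$, and $\omega$ is a steady capillary wave of finite depth that satisfies \eqref{E-sinh}. We extend it to $|\psi|\le h$ by $\omega(\bar\zeta)=\overline{\omega(\zeta)}$.

We use two properties of the \emph{transfer matrix} of \eqref{E-system}, which takes $f(\varphi)$ to $f(\varphi+i\psi)$. First, it has determinant one, is entire in $p$, and equals the identity at $p=0$. For $p$ in a bounded set it is bounded and Lipschitz in $p$, uniformly in $\varphi$ and $\psi$. Second, for complex $p$ with $|p|\ge1$,
\begin{equation}\label{E-WKB}
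w_\pm(\varphi+i\psi)=e^{\pm ip\psi/2}w_\pm(\varphi)+O\big(|p|^{-1}e^{|\psi\Im p|/2}\,|w(\varphi)|\big).
\end{equation}
Indeed, Gronwall's inequality gives $|w(\varphi+i\psi)|\le Ce^{|\psi\Im p|/2}|w(\varphi)|$. The functions $\tilde w_\pm=w_\pm\pm\omega'w_\mp/(2p)$ satisfy $\tilde w_\pm'=\pm\frac12p\tilde w_\pm+O(|w|/|p|)$, and \eqref{E-WKB} follows by variation of constants.

\subsection{Null solutions}

\begin{lemma}\label{L-Weyl}
For each $p>0$ there are two linearly independent null solutions $f$ and $\tilde f$ that are real on the bed. The solution $f$ depends continuously on $p$, has positive components on the bed, and satisfies $f(0)=(1,e^{\ell_0})$ with
\[
|\ell_0|\le\|\tau\|_\infty,\qquad |\ell_0-\omega(0)|\le\|\omega'\|_\infty/p .
\]
Moreover, $f_1f_2$ has no zeros in $\overline\D$.
\end{lemma}

\begin{proof}
On the bed, $\omega$ is real, and $\ell=\log(f_2/f_1)$ has to solve
\[
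\ell'=-p\sinh(\ell-\omega).
\]
The interval $|\ell|\le\|\tau\|_\infty$ is forward invariant, and the distance between two solutions decreases at least at the exponential rate $p$. So there is exactly one bounded solution $\ell_p$ on $\R$. The same contraction shows that $p\mapsto\ell_p$ is continuous in the supremum norm, and that $|\ell_p-\omega|\le\|\omega'\|_\infty/p$.

Let $f$ be the corresponding solution of \eqref{E-system} with $f_1(0)=1$. On the bed, $f_1'/f_1=\frac12pe^{\ell_p-\omega}$ has a positive lower bound, so $f\to0$ as $\varphi\to-\infty$. The transfer matrices are bounded, so the same is true on the surface, and $f$ is null. Reversing the direction of $\varphi$, we obtain a real solution $\tilde f$ with $\tilde f_2/\tilde f_1<0$ on the bed, which tends to zero as $\varphi\to+\infty$. It is null and independent of $f$.

Consider $G_p=f_2/f_1$ as a map from $\overline\D$ to the Riemann sphere. By the properties of $\ell_p$ and of the transfer matrices, $G_p$ depends continuously on $p$ in the chordal metric, uniformly on $\overline\D$. Let $J$ be the set of $p>0$ for which $\log|G_p|$ is bounded on $\overline\D$. Then $J$ is open and contains all small $p$.

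On the surface, $Q(f,f)=0$ gives $\big|1-|G_p|^2\big|\le2p|G_p|$, and hence $\big|\log|G_p|\big|\le p$. For $p\in J$ the function $\log|G_p|$ is bounded and harmonic, so the maximum principle yields
\[
\big|\log|G_p|\big|\le p+\|\tau\|_\infty\qquad\text{on }\overline\D .
\]
Thus $J$ is also closed in $(0,\infty)$, and $J=(0,\infty)$. Since $f_1$ and $f_2$ have no common zero, neither of them vanishes.
\end{proof}

\begin{lemma}\label{L-zeros}
There are numbers $0<p_1<p_2<\cdots$, with $p_n=n\pi/h+o(1)$, such that for $p=p_n$ every solution that is real on the bed is null.
\end{lemma}

\begin{proof}
Let $\mu(p)$ be the constant that Lemma~\ref{L-form} associates with the solution $f$ of Lemma~\ref{L-Weyl}. A solution that is real on the bed has the form $g=af+b\tilde f$ with $a,b\in\R$, and
\[
Q(g,g)=2ab\,[\tilde f,f]\Re\mu,
\]
because the Wronskian is real. We therefore look for zeros of $\Re\mu$.

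Let $\Phi(p)$ be the argument of $f_1f_2$ at $\zeta=ih$, continued along the vertical segment from the value $0$ at $\zeta=0$. By Lemma~\ref{L-Weyl}, it is well defined and continuous in $p$. Let $\Psi(p)\in(-\frac\pi2,\frac\pi2)$ be the argument of the right-hand side of \eqref{E-positive} at $\zeta=ih$. Then $\Theta=\Psi-\Phi$ is a continuous argument of $\mu$ on $(0,\infty)$.

As $p\to0$, the transfer matrices tend to the identity, and $|X|\le p|f_1f_2|$. So both $\Phi$ and $\Psi$ tend to zero. As $p\to\infty$, we have $w_+(0)>0$ and $w_-(0)/w_+(0)=O(1/p)$. By \eqref{E-WKB}, both $e^{\omega/2}f_1$ and $e^{-\omega/2}f_2$ are equal to
\[
\tfrac12w_+(0)e^{ip\psi/2}\big(1+O(1/p)\big)\qquad\text{at }\zeta=i\psi,\quad 0\le\psi\le h .
\]
Hence $\Phi=ph+o(1)$. Also $X=\frac14pw_+(0)^2(1+o(1))$ at $\zeta=ih$, so that $\Psi\to\pi/2$. Altogether,
\[
\Theta(0+)=0,\qquad \Theta(p)=\tfrac\pi2-ph+o(1)\quad\text{as }p\to\infty .
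\]
For $n\ge1$, let $p_n$ be the smallest $p$ with $\Theta(p)=\frac\pi2-n\pi$. These numbers have the required properties.
\end{proof}

\subsection{Reduction to an ordinary differential equation}

\begin{proposition}\label{P-ODE}
There is a real constant $C\ne0$ such that $C\omega''+\sinh\omega=0$.
\end{proposition}

\begin{proof}
For $\varphi\in\R$, $p\in\C$ and $\xi\in\R^2$, let $g$ be the solution of \eqref{E-system} with $g(\varphi)=\xi$. Write $g^\pm=g(\varphi\pm ih)$, and define a symmetric matrix $M(p,\varphi)$ by
\[
M_{11}\xi_1^2+2M_{12}\xi_1\xi_2+M_{22}\xi_2^2
=g_1^+g_1^--g_2^+g_2^-+ip\big(e^{i\theta}g_1^+g_2^--e^{-i\theta}g_2^+g_1^-\big),
\]
where $\theta$ is evaluated at $\varphi+ih$. The entries of $M$ are entire in $p$, and $M(0,\varphi)=\operatorname{diag}(1,-1)$. The symmetry $(p,g_2)\mapsto(-p,-g_2)$ shows that $M_{11}$ and $M_{22}$ are even in $p$, while $M_{12}$ is odd.

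For real $p$ we have $g^-=\overline{g^+}$, and the quadratic form equals $Q(g,g)$. So $M$ is real for real $p$, and Lemma~\ref{L-zeros} gives
\begin{equation}\label{E-common}
M(\pm p_n,\varphi)=0\qquad\text{for all }n\ge1\text{ and }\varphi\in\R .
\end{equation}
Also, the value of the quadratic form at $g(\varphi)$ is independent of $\varphi$, for every solution $g$ that is real on the bed. Differentiating it and using \eqref{E-system}, we get
\begin{equation}\label{E-Lax}
\partial_\varphi M_{11}=-pe^{\omega}M_{12},\qquad
\partial_\varphi M_{12}=-\tfrac12p\,\big(e^{-\omega}M_{11}+e^{\omega}M_{22}\big).
\end{equation}
Here and in the rest of the proof, $\omega=\omega(\varphi)$.

Next we let $|p|\to\infty$. In terms of the variables $w_\pm$ that belong to $g$, the factor of $ip$ in the definition of $M$ is
\[
\tfrac12\big(w_-(\varphi+ih)\,w_+(\varphi-ih)-w_+(\varphi+ih)\,w_-(\varphi-ih)\big).
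\]
Since $w_+(\varphi)w_-(\varphi)=e^\omega\xi_1^2-e^{-\omega}\xi_2^2$, estimate \eqref{E-WKB} gives
\begin{equation}\label{E-Masymp}
M(p,\varphi)=p\sin(ph)\operatorname{diag}(e^{\omega},-e^{-\omega})+O\big(e^{h|\Im p|}\big).
\end{equation}
On the circles $|p|=(N+\frac12)\pi/h$, the quantity $|\sin(ph)|e^{-h|\Im p|}$ is bounded away from zero. By Rouch\'e's theorem, $M_{11}(\cdot,0)$ has exactly $2N+2$ zeros inside such a circle when $N$ is large. The points $\pm p_n$ account for exactly $2N$ of them. Counting multiplicity, there remains a single pair $\pm p_*$. We have $p_*\ne0$, and $p_*^2$ is real since the set of zeros is invariant under conjugation.

The even entire function
\[
\Pi(p)=\frac{M_{11}(p,0)}{1-p^2/p_*^2}
\]
has simple zeros at $\pm p_n$ and no others, and $\Pi(0)=1$. By \eqref{E-common}, $M/\Pi$ is entire for every $\varphi$. On the circles above, \eqref{E-Masymp} shows that
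\[
M/\Pi=Cp^2\operatorname{diag}(e^{\omega},-e^{-\omega})+O(|p|),\qquad C=-e^{-\omega(0)}/p_*^2 .
\]
So $M/\Pi$ is a polynomial in $p$. Its parity and its value at $p=0$ give
\[
M_{11}/\Pi=1+Cp^2e^{\omega},\qquad M_{22}/\Pi=-1-Cp^2e^{-\omega},\qquad M_{12}/\Pi=p\,b(\varphi)
\]
for some function $b$. Now \eqref{E-Lax} reduces to $C\omega'=-b$ and $b'=\sinh\omega$. This proves the equation on the bed, and hence in the whole strip.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-finite}]
If $C<0$, then $\omega^2$ is convex and bounded on the bed, and the wave is flat. So $C>0$. On the bed, $\omega$ then oscillates periodically between two values $\pm\omega_0$, and
\begin{equation}\label{E-energy}
C\omega'^2=2(\cosh\omega_0-\cosh\omega).
\end{equation}
Translate $\varphi$ so that $\omega(0)=0$ and $\omega'(0)>0$. Put
\[
t=\tanh(\omega/4),\qquad k=\tanh^2(\omega_0/4),\qquad \nu=\frac1{(1-k)\sqrt C}.
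\]
Then \eqref{E-energy} becomes $t'^2=\nu^2(k-t^2)(1-kt^2)$, so that $t=\sqrt k\,\sn(\nu\zeta,k)$. This is \eqref{E-Kinnersley}. The function $t$ omits the value $1$ on $\overline\D$, whereas $\sqrt k\,\sn(K+iK'/2,k)=1$. Hence $\nu h<K'/2$.

On the line $\varphi=K/\nu$, the function $t=\sqrt k/\dn(\nu\psi,k')$ is real, and
\[
\frac{\tau_\psi}{\sinh\tau}=\frac{t_\psi}{t}\cdot\frac{1-t^2}{1+t^2}.
\]
Setting this equal to one at $\psi=h$ gives \eqref{E-dispersion}.
\end{proof}

\begin{remark}
All the waves listed in Theorems~\ref{T-deep} and~\ref{T-finite} occur. In both cases $|\tanh(\omega/4)|$ stays below a constant less than one on $\overline\D$, and \eqref{E-energy} holds with real constants. Taking imaginary parts in \eqref{E-energy} and in $C\omega''=-\sinh\omega$ gives $\theta_{\varphi\varphi}\sinh\tau=\theta_\varphi\tau_\varphi\cosh\tau$. So $\theta_\varphi$ is a constant multiple of $\sinh\tau$ on each horizontal line. It is therefore enough to check \eqref{E-sinh} at one point where $\tau\neq0$, as we did.
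\end{remark}

\section{Two free surfaces}\label{S-sheet}

A sheet corresponds to a strip $|\psi|<h$ with Bernoulli's law on both sides. We fix the period $2\pi$ and keep a parameter $\Lambda>0$, so that the boundary conditions are
\begin{equation}\label{E-sheet}
\pm\tau_\psi=\Lambda\sinh\tau\qquad\text{on }\psi=\pm h .
\end{equation}
We bifurcate from a four-dimensional kernel without imposing evenness, as M{\ae}hlen and Svensson Seth \cite{MS} did for the capillary-gravity Whitham equation. Translation invariance removes one of the two equations for the phases. Here a conserved density of the mKdV equation removes the other.

\begin{proof}[Proof of Theorem~\ref{T-sheet}]
For a real function $s\in H^4(\R/2\pi\mathbb Z)$, let $\tau$ be the periodic harmonic function with $\tau(\varphi,h)=s(\varphi)$ and $\tau(\varphi,-h)=s(\varphi+\pi)$. Its conjugate $\theta$ is periodic, and we take it to have mean zero. Then
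\begin{equation}\label{E-glide}
\omega(\bar\zeta+\pi)=\overline{\omega(\zeta)} .
\end{equation}
We have $\tau_\psi(\cdot,h)=\mathcal G_hs$, where $\mathcal G_h$ is the Fourier multiplier with symbol $j\tanh(jh)$ for even $j$ and $j\coth(jh)$ for odd $j$. Both conditions in \eqref{E-sheet} are equivalent to $\mathcal G_hs=\Lambda\sinh s$.

Let $\tanh h_0=1/\sqrt3$ and $\Lambda_0=\sqrt3$, so that $\coth h_0=2\tanh 2h_0=\Lambda_0$. Both $j\tanh(jh_0)$ and $j\coth(jh_0)$ increase with $|j|$. Hence the kernel of $\mathcal G_{h_0}-\Lambda_0\colon H^4\to H^3$ consists of the modes $|j|=1,2$. Put
\[
s=\varepsilon(s_0+w),\qquad s_0=\cos\varphi+\sin2\varphi,
\]
with $w$ orthogonal to the kernel. The map $\mathcal F=\varepsilon^{-1}(\mathcal G_hs-\Lambda\sinh s)$ is smooth in $(\varepsilon,w,h,\Lambda)$, including at $\varepsilon=0$.

Discard the components of $\mathcal F$ along $\sin\varphi$ and $\cos2\varphi$. The derivative of what remains with respect to $(w,h,\Lambda)$ is invertible at $(0,0,h_0,\Lambda_0)$, because $\coth h$ and $2\tanh2h$ have derivatives of opposite signs. For small $\varepsilon$, the implicit function theorem gives $(w,h,\Lambda)=(0,h_0,\Lambda_0)+o(1)$ such that
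\[
\mathcal F=c_1\sin\varphi+c_2\cos2\varphi .
\]
We show that $c=(c_1,c_2)$ vanishes.

Write $r=\mathcal G_hs$ and $R=\Lambda\sinh s$, so that $r-R=\varepsilon\mathcal F$. Integrals below are over one period. Since the symbol of $\mathcal G_h$ is real and even,
\begin{equation}\label{E-first}
\int(r-R)\,s'\,d\varphi=0 .
\end{equation}
The integral $\int(\omega''^2+\frac14\omega'^4)\,d\varphi$ is independent of $\psi$, and by \eqref{E-glide} it is real. On $\psi=h$ we have $\omega'=s'-ir$, and the imaginary part gives
\[
\int\big(2s''r'+s'^3r-s'r^3\big)\,d\varphi=0 .
\]
The same identity holds with $R$ in place of $r$, because $2s''R'+s'^3R=(\Lambda s'^2\cosh s)'$ and $s'R^3$ is also a derivative. Subtracting the two identities, we get
\begin{equation}\label{E-second}
\int(r-R)\big(2s'''-s'^3+s'(r^2+rR+R^2)\big)\,d\varphi=0 .
\end{equation}
For $\varepsilon\ne0$, equations \eqref{E-first} and \eqref{E-second} say that $\mathcal F$ is orthogonal to $s_0'+o(1)$ and to $s_0'''+o(1)$, with errors in $L^2$. That is,
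\[
c_1-2c_2=o(1)|c|,\qquad c_1-8c_2=o(1)|c| .
\]
Hence $c=0$ for small $\varepsilon$. We have solved \eqref{E-sheet}, and the solution is smooth by elliptic regularity.

Since $Z'=e^{-\omega}$ is close to $1$, the map $Z$ is injective. By \eqref{E-glide}, its increment over a period is real, and the two surfaces are periodic graphs related by a glide reflection. Suppose that the upper one had a vertical axis of symmetry. Its curvature, and by Bernoulli's law the speed, would be even functions of the arclength measured from that axis. Then $s$ would be even about some point $\varphi_0$. The first Fourier mode of $s$ requires $\varphi_0\in\pi\mathbb Z$, but the second mode is odd about these points. This is a contradiction.
\end{proof}

\section{Euler equations}\label{S-Euler}

\subsection{Constant vorticity}
We reduce this problem to the capillary one by means of a holomorphic quadratic differential, a device that goes back to Hopf and is familiar from overdetermined problems; see for instance \cite{CFM}.

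\begin{proof}[Proof of Theorem~\ref{T-vorticity}]
Write $Z'=e^{-\omega}$ as before, although $\zeta$ is now only a conformal variable. Let $(u,v)$ be the velocity, with $v_x-u_y=\gamma$, and let $z=x+iy$. The function
\[
V=u-iv+\tfrac{i}{2}\gamma\bar z
\]
is holomorphic in $\Omega$, and $V'$ is bounded. The boundary is a streamline on which the pressure is constant, so the speed is constant there. Thus $u-iv=ce^{i\theta}$ on the surface, for some $c\in\R$. Differentiating $V\circ Z$ along the surface and multiplying by $-iZ'$, we find
\[
-iV'(Z)Z'^2=c\,\theta_\varphi e^{-\tau}+\tfrac12\gamma e^{-2\tau}.
\]
The left-hand side is bounded and holomorphic in $\D$, and real on the boundary. It is therefore a real constant $b$, and
\[
c\,\tau_\psi=-be^{\tau}+\tfrac12\gamma e^{-\tau}\qquad\text{on the surface}.
\]
If $c=0$, then $\tau$ is constant, since $\gamma\ne0$. Otherwise this is an equation of the form \eqref{E-AB}. By Lemma~\ref{L-normal} and Theorem~\ref{T-deep}, the boundary is a line or is similar to a Crapper profile. In the latter case $e^\tau$ and $e^{-\tau}$ are linearly independent on the surface, so $\Omega$ and $\gamma$ determine $c$. They then determine the boundary values of $V$, and hence the flow.
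\end{proof}

\subsection{Symmetric solutions}
Consider finally the time-dependent Euler equations without gravity in $-d<y<\eta(t,x)$. The bed is impermeable, and on the surface
\[
v=\eta_t+u\eta_x,\qquad P=-T\eta_{xx}(1+\eta_x^2)^{-3/2}.
\]
Following \cite{BEGP}, a solution is \emph{horizontally symmetric} if $u$ and $\eta$ are even, and $v$ is odd, about $x=\lambda(t)$ for some $C^1$ function $\lambda$. For this system, principle (P1) holds in both directions.

\begin{corollary}
Let $T>0$. A smooth irrotational solution that is periodic in $x$ is horizontally symmetric if and only if it is a travelling wave. In that case it is a uniform flow or a Kinnersley wave.
\end{corollary}

\begin{proof}
Consider a travelling wave in its own frame. If the mass flux is nonzero, Remark~\ref{R-physical} and Theorem~\ref{T-finite} apply, and the wave is uniform or is given by \eqref{E-Kinnersley}. The latter is symmetric about the image of the line $\varphi=K/\nu$. If the flux is zero, the fluid is at rest, and the surface is a periodic graph of constant curvature, hence flat.

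For the converse we separate parities, as in \cite{EHR,BEGP}. Use $x-\lambda(t)$ as the horizontal coordinate, and let $P_o$ be the odd part of the pressure. The equations then give
\[
\eta_t=0,\qquad (u_t,v_t)=-\nabla P_o,\qquad v=(u-\dot\lambda)\eta_x\ \text{ on the surface}.
\]
The function $P_o$ is periodic and harmonic, vanishes on the surface, and has zero normal derivative on the bed. So $P_o=0$, and $u$, $v$, $\eta$ are independent of time in these coordinates. Unless the surface is flat, the last equation shows that $\dot\lambda$ is constant. If the surface is flat, the flow is uniform.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} {\sc C.~J. Amick and J.~F. Toland}, {\em Uniqueness and related analytic properties for the Benjamin--Ono equation---a nonlinear Neumann problem in the plane}, Acta Math., 167 (1991), pp.~107--126.

\bibitem{BV} {\sc M.~G. Blyth and J.-M. Vanden-Broeck}, {\em New solutions for capillary waves on fluid sheets}, J. Fluid Mech., 507 (2004), pp.~255--264.

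\bibitem{BEGP} {\sc G.~Bruell, M.~Ehrnstr\"om, A.~Geyer, and L.~Pei}, {\em Symmetric solutions of evolutionary partial differential equations}, Nonlinearity, 30 (2017), pp.~3932--3950.

\bibitem{CFM} {\sc A.~Cerezo, I.~Fern\'andez, and P.~Mira}, {\em On the classification of Serrin planar domains}, preprint.

\bibitem{CEW} {\sc A.~Constantin, M.~Ehrnstr\"om, and E.~Wahl\'en}, {\em Symmetry of steady periodic gravity water waves with vorticity}, Duke Math. J., 140 (2007), pp.~591--603.

\bibitem{CS} {\sc W.~Craig and P.~Sternberg}, {\em Symmetry of solitary waves}, Comm. Partial Differential Equations, 13 (1988), pp.~603--633.

\bibitem{Cra} {\sc G.~D. Crapper}, {\em An exact solution for progressive capillary waves of arbitrary amplitude}, J. Fluid Mech., 2 (1957), pp.~532--540.

\bibitem{Cro} {\sc D.~G. Crowdy}, {\em A new approach to free surface Euler flows with capillarity}, Stud. Appl. Math., 105 (2000), pp.~35--58.

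\bibitem{EHR} {\sc M.~Ehrnstr\"om, H.~Holden, and X.~Raynaud}, {\em Symmetric waves are traveling waves}, Int. Math. Res. Not., 2009 (2009), pp.~4578--4596.

\bibitem{Gar} {\sc P.~Garabedian}, {\em Surface waves of finite depth}, J. Analyse Math., 14 (1965), pp.~161--169.

\bibitem{HW} {\sc V.~M. Hur and M.~H. Wheeler}, {\em Exact free surfaces in constant vorticity flows}, J. Fluid Mech., 896 (2020), R1.

\bibitem{IPTT} {\sc M.~Ifrim, B.~Pineau, D.~Tataru, and M.~A. Taylor}, {\em No pure capillary solitary waves exist in 2D finite depth}, SIAM J. Math. Anal., 54 (2022).

\bibitem{IT} {\sc M.~Ifrim and D.~Tataru}, {\em No solitary waves in 2D gravity and capillary waves in deep water}, Nonlinearity, 33 (2020); arXiv:1808.07916.

\bibitem{Kin} {\sc W.~Kinnersley}, {\em Exact large amplitude capillary waves on sheets of fluid}, J. Fluid Mech., 77 (1976), pp.~229--241.

\bibitem{KL} {\sc V.~Kozlov and E.~Lokharu}, {\em Small-amplitude steady water waves with critical layers: non-symmetric waves}, arXiv:1701.04991, 2017.

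\bibitem{MS} {\sc O.~M{\ae}hlen and D.~Svensson Seth}, {\em Asymmetric travelling wave solutions of the capillary-gravity Whitham equation}, SIAM J. Math. Anal., 56 (2024).

\bibitem{Nie} {\sc L.~Niebel}, {\em Global rigidity of two-dimensional bubbles}, preprint, 2025.

\bibitem{Oka} {\sc H.~Okamoto}, {\em Uniqueness of Crapper's pure capillary waves of permanent shape}, J. Math. Sci. Univ. Tokyo, 12 (2005), pp.~67--75.

\bibitem{OS} {\sc H.~Okamoto and M.~Sh\=oji}, {\em The Mathematical Theory of Permanent Progressive Water-Waves}, World Scientific, River Edge, NJ, 2001.

\bibitem{Skl} {\sc E.~K. Sklyanin}, {\em Boundary conditions for integrable equations}, Funct. Anal. Appl., 21 (1987), pp.~164--166.

\bibitem{Tan} {\sc S.~Tanveer}, {\em Some analytical properties of solutions to a two-dimensional steadily translating inviscid bubble}, Proc. Roy. Soc. London Ser. A, 452 (1996), pp.~1397--1410.

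\bibitem{Tol} {\sc J.~F. Toland}, {\em The Peierls--Nabarro and Benjamin--Ono equations}, J. Funct. Anal., 145 (1997), pp.~136--150.

\bibitem{WYZ} {\sc Y.~Wang, S.~Yan, and M.~Zhou}, {\em Asymmetric periodic water waves in finite depth}, arXiv:2609.08150, 2026.

\bibitem{WC} {\sc R.~Wegmann and D.~Crowdy}, {\em Shapes of two-dimensional bubbles deformed by circulation}, Nonlinearity, 13 (2000), pp.~2131--2141.

\bibitem{Zuf} {\sc J.~A. Zufiria}, {\em Non-symmetric gravity waves on water of infinite depth}, J. Fluid Mech., 181 (1987), pp.~17--39.

\end{thebibliography}

\end{document}
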